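\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=26mm,vmargin=28mm]{geometry}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\b{\mathfrak{b}}
\def\h{\mathfrak{h}}
\def\O{\mathcal{O}}
\def\lam{\lambda}
\def\A{\mathbf{A}}
\def\eps{\epsilon}
\def\sB{\mathsf{B}}
\def\cS{\mathcal{S}}
\def\cM{\mathcal{M}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\tP{\widetilde{\mathcal{P}}}
\def\tQ{\widetilde{\mathcal{Q}}}
\def\tB{\widetilde{B}}
\def\tU{\widetilde{U}}
\def\tW{\widetilde{W}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\id{id}
\DeclareMathOperator\Id{Id}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\ad{ad}

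\swapnumbers
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[The center of parabolic category $\mathcal O$]
{The center of the parabolic BGG category in arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the center of the parabolic BGG category $\O_\lam^\p$, as a graded algebra, for every complex semisimple Lie algebra, every parabolic subalgebra $\p$ and every dominant integral weight $\lam$, regular or singular. It is the associated graded algebra of an explicit filtration on the functions on a finite set, and its dimension is the number of simple modules. This extends to all types the work of Brundan and Stroppel on Khovanov's conjecture in type $A$. For regular $\lam$ the center is the cohomology ring of a Springer fiber under a condition on the top cohomology, but not in general. The proof combines the symmetric structure on the endomorphism algebras of projective-injective modules with a vanishing theorem for graded modules over $\C[\h]\rtimes W$.
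\end{abstract}

\maketitle

\section{Introduction}

The center is a basic invariant of a finite-dimensional algebra, and it is often hard to compute. For a symmetric algebra it is dual to the cocenter, which is more accessible because additive functors act on it. In this paper we use this duality to compute the centers of the parabolic Bernstein--Gelfand--Gelfand (BGG) categories.

Let $\g$ be a complex semisimple Lie algebra with Borel subalgebra $\b$, Cartan subalgebra $\h\subset\b$ and Weyl group $W$. Let $\p\supseteq\b$ be the parabolic subalgebra given by a set $I$ of simple roots, and $W_I$ its Weyl group. Let $\lam$ be an integral weight which is dominant for the dot action, with stabilizer $W_\lam$. We write $Z(\O_\lam^\p)$ for the endomorphism algebra of the identity functor of the corresponding parabolic category $\O_\lam^\p$. It inherits the Koszul grading of \cite{BGS,Ba}, whose degrees we divide by two.

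For $\p=\b$, Soergel \cite{So1} identified the center with the $W_\lam$-invariants in the coinvariant algebra. Khovanov \cite{Kh} conjectured that in type $A$ the algebra $Z(\O_0^\p)$ is the cohomology ring of the Springer fiber $\mathcal B_e$, where $e$ is a regular nilpotent element of the Levi factor of $\p$. This was proved by Brundan \cite{Br1,Br2} and Stroppel \cite{St2}. Brundan also treated the singular weights in type $A$, where the answer is the cohomology of a Spaltenstein variety \cite{BO}. Ehrig and Stroppel \cite{ES} obtained an analogue for isotropic Grassmannians, and a relation between such centers and cohomology rings is among the predictions of symplectic duality \cite{BLPPW,BLPW}. In type $A$ the center of $U(\g)$ maps onto $Z(\O_\lam^\p)$, but this fails already in type $B_2$. To our knowledge the following problem has remained open, even as regards the dimension.

\begin{problem}\label{problem}
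Determine the graded algebra $Z(\O_\lam^\p)$ for arbitrary $\g$, $\p$ and $\lam$. Is its dimension the number of simple modules? Is $Z(\O_0^\p)$ isomorphic to $H^*(\mathcal B_e)$?
\end{problem}

Our answer is expressed in terms of $W$ alone. Choose $\nu\in\h$ with stabilizer $W_I$, and let $\C^X$ be the algebra of functions on the orbit $X:=W\nu$. Let $\Omega\in\C W$ be the sum of all reflections, and let $E\subseteq\C^X$ be the eigenspace of $\Omega$ for its least eigenvalue. Put
$$
G_j:=\operatorname{span}\{fu \mid u\in E,\ f\in\C[\h],\ \deg f\le j\},
$$
and let $G_j^\lam\subseteq G_j$ be the subspace on which $W_\lam$ acts by the sign character. Let $X_\lam$ be the set of free $W_\lam$-orbits in $X$. Functions in $G_j^\lam$ vanish on all other orbits, so they can be multiplied by elements of $\C^{X_\lam}$. We filter the algebra $\C^{X_\lam}$ by
$$
F_k:=\{z\in\C^{X_\lam}\mid zG_j^\lam\subseteq G_{j+k}^\lam\ \text{ for all $j\in\Z$}\}.
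$$
For regular $\lam$ this is simply $F_k=\{z\in\C^X\mid zE\subseteq G_k\}$.

\begin{thm}\label{main}
For all $\g$, $\p$ and $\lam$ there is an isomorphism of graded algebras
$$
Z(\O_\lam^\p)\cong\gr_F\C^{X_\lam}.
$$
In particular, $\dim Z(\O_\lam^\p)$ is the number of isomorphism classes of simple modules in $\O_\lam^\p$.
\end{thm}

\begin{cor}\label{springer}
Normalize the Springer action so that $H^0(\mathcal B_e)$ is trivial. If $H^{\mathrm{top}}(\mathcal B_e)\cong E$ as $W$-modules, then $Z(\O_0^\p)\cong H^*(\mathcal B_e)$ as graded algebras. If $\dim H^{\mathrm{top}}(\mathcal B_e)\ne\dim E$, then there is no such isomorphism.
\end{cor}

The first case always occurs in type $A$, and both cases occur in type $D_4$ (Remark~\ref{D4}).

Let us describe the steps of the proof. Hu and Lam \cite{HL} showed that the endomorphism algebra of a projective-injective module in $\O_\lam^\p$ is symmetric, the regular case being due to Mazorchuk and Stroppel \cite{MS}. Their idea, which also underlies the argument of Coulembier and Mazorchuk in the appendix of \cite{HL}, is to move a trace form from the regular block to the wall by translation functors satisfying $T_0^\lam T^0_\lam\cong\Id^{\oplus|W_\lam|}$. We apply this idea to all trace forms at once, that is, to the cocenter, and we do so over a one-parameter deformation. The problem is then to show that the deformed cocenter of the regular block is torsion-free. This cocenter is a module over $\C[\h]\rtimes W$, and Kazhdan--Lusztig cells exhibit it as a quotient of a universal module. The main new ingredient, Theorem~\ref{vanishing}, implies that the universal module is torsion-free.

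Computing a center through the cocenter is a familiar strategy for Hecke and quiver Hecke algebras, see \cite{GR,SVV,BHLW} and the recent work \cite{HMSW}. Deformations of $\O^\p$ were used to study its center in \cite{St2,BLPPW}. Theorem~\ref{vanishing} is modelled on a theorem of Kato \cite{Ka}, in which the characters of $W$ are ordered by the Springer correspondence. We need to order them by the eigenvalues of $\Omega$, which is closer to the algorithm of Geck and Malle \cite{GM}. Our proof uses a Cherednik bimodule of a known kind, an algebraic form of the homology of an unramified affine Springer fiber \cite{GKM}. Such bimodules and their flatness properties were studied by Boixeda Alvarez and Losev \cite{BL}.

\smallskip

Section 2 contains two general facts on centers and cocenters. In Section 3 we prove the vanishing theorem. In Section 4 we compute the deformed cocenter and deduce Theorem~\ref{main} and Corollary~\ref{springer}. The bimodule needed in Section 3 is constructed in the appendix.

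\bigskip

\noindent{\it Notations:} We put $n:=\dim\h$, $S:=\C[\h]$ and $\A:=S\rtimes W$, graded by $\deg\h^*=1$ and $\deg W=0$. The letter $t$ denotes a central variable of degree $1$. The root system is $\Phi$, and $\Phi^+$ is the set of positive roots. Cohomology has complex coefficients, and $H^{2k}$ is placed in degree $k$.

\section{Centers and cocenters of symmetric algebras}

The cocenter $\Tr\mathcal C$ of a $\C$-linear additive category $\mathcal C$ is the quotient of $\bigoplus_Y\End(Y)$ by the span of all $fg-gf$, where $f:Y\to Y'$ and $g:Y'\to Y$. If every object is a summand of a sum of copies of $Y$ and $B=\End(Y)$, then $\Tr\mathcal C=\Tr B:=B/[B,B]$. Cocenters commute with base change. A linear functor $T$ induces a map $\Tr T$, which depends only on the isomorphism class of $T$ and is additive in $T$.

\begin{lem}\label{transfer}
Let $T:\mathcal C\to\mathcal D$ and $T':\mathcal D\to\mathcal C$ be linear functors with $TT'\cong\Id^{\oplus k}$ for some $k>0$. Then $\Tr T'$ is an isomorphism from $\Tr\mathcal D$ onto the image of $\Tr(T'T)$.
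\end{lem}

\begin{proof}
Since $\Tr T\circ\Tr T'=k\cdot\id$, the map $\Tr T'$ is injective and $\Tr T$ is surjective.
\end{proof}

For a graded $\C[t]$-module $Y$ we have $Y[t^{-1}]\cong(Y/(t-1)Y)[t^{\pm1}]$. In particular, a graded map which is injective at $t=1$ has a $t$-torsion kernel.

\begin{prop}\label{lift}
Let $\tB$ be a graded $\C[t]$-algebra, and put $B:=\tB/t\tB$ and $B':=\tB/(t-1)\tB$. Assume that $\tB$ and $\Tr\tB$ are free of finite rank over $\C[t]$, and that $B$ has a homogeneous symmetrizing form. Let $\Gamma_j\subseteq\Tr B'$ be the image of $(\Tr\tB)_j$. Then $B'$ is symmetric, and $Z(B)$ is the associated graded algebra of $Z(B')$ for the filtration by the subspaces
$$
\{z\in Z(B')\mid z\Gamma_j\subseteq\Gamma_{j+k}\ \text{ for all $j$}\},\qquad k\in\Z.
$$
\end{prop}

\begin{proof}
As $\Tr\tB$ is graded free, the given form lifts to a homogeneous $\C[t]$-linear map $\tau:\Tr\tB\to\C[t]$. The induced map $\tB\to\Hom_{\C[t]}(\tB,\C[t])$ is bijective modulo $t$, hence bijective. So $\tB$ and $B'$ are symmetric. For each of the three algebras, $z\mapsto\tau(z\,\cdot\,)$ identifies the center with the dual of the cocenter. Since $\Tr\tB$ is free, $Z(\tB)$ therefore specializes to $Z(B)$ at $t=0$ and to $Z(B')$ at $t=1$.

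Regard $\tB$ as a subalgebra of $B'[t^{\pm1}]$, so that $\Tr\tB=\bigoplus_j\Gamma_jt^j$. Let $z\in Z(B')$. If $zt^k\in\tB$, then $zt^k$ preserves $\Tr\tB$. Conversely, if $zt^k$ preserves $\Tr\tB$, then $\tau(zt^k\tB)\subseteq\C[t]$ and so $zt^k\in\tB$. Thus $Z(\tB)$ is the Rees algebra of the stated filtration.
\end{proof}

\section{Graded modules over $S\rtimes W$}

The element $\Omega$ acts on an irreducible $W$-module $\chi$ by an integer $\omega(\chi)$, which we call the \emph{level} of $\chi$. A $W$-module is said to have level $\geq r$ (or $r$, or $<r$) if all its irreducible constituents do. Tensoring with $\sgn$ changes the sign of the level. Recall that all irreducible $W$-modules are self-dual.

\begin{dfn}
Let $D(\chi)$ be the quotient of the graded $\A$-module $S\otimes\chi$ by the submodule generated by all isotypic components of level $\geq\omega(\chi)$ in positive degrees.
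\end{dfn}

\begin{thm}\label{vanishing}
For every irreducible $\chi$ and every $i$, the $W$-module $\Tor_i^S(\C,D(\chi))$ has level $\geq\omega(\chi)$.
\end{thm}

For $c\in\C$, the rational Cherednik algebra $H_c$ is generated by $W$, commuting elements $x\in\h^*$ and commuting elements $y\in\h$, with the usual action of $W$ by conjugation and the relations
$$
[y,x]=\langle x,y\rangle-c\sum_{\alpha\in\Phi^+}\langle\alpha,y\rangle\langle x,\alpha^\vee\rangle s_\alpha .
$$
Fix dual bases $x_i$ and $y_i$ which are orthonormal for a $W$-invariant form. We filter $H_c$ by the degree in $x$, so that $\gr H_c=\C[x,y]\rtimes W$ and $S=\C[x]$. The element
\begin{equation}\label{euler}
\mathbf h:=\sum_ix_iy_i+\frac n2-c\,\Omega=\sum_iy_ix_i-\frac n2+c\,\Omega
\end{equation}
satisfies $[\mathbf h,x_i]=x_i$ and $[\mathbf h,y_i]=-y_i$. Together with $\mathbf e:=-\frac12\sum x_i^2$ and $\mathbf f:=\frac12\sum y_i^2$ it forms a $W$-invariant $\mathfrak{sl}_2$-triple (see \cite{BEG}). The next proposition is proved in the appendix.

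\begin{prop}\label{bimodule}
Let $c$ be irrational and let $m$ be a positive integer. There is a filtered $H_{c+m}$-$H_c$-bimodule $\cM$, with exhaustive filtration bounded below, such that the following hold for $M:=\gr\cM$.
\begin{enumerate}
\item[(i)] The left and right actions of $\C[x,y]^W$ on $M$ agree, and $M$ is finitely generated of rank $|W|$ over $\C[x,y]$ on either side.
\item[(ii)] The Koszul complex of $x_1,\dots,x_n$ on $M$ has no higher homology, both for the left action and for the right action.
\item[(iii)] The operator $\ad\mathbf h:v\mapsto\mathbf hv-v\mathbf h$ on $\cM$ is locally finite.
\end{enumerate}
\end{prop}

Fix such a bimodule. By (i), $\ad\mathbf h$ preserves the filtration. We call its generalized eigenvalues \emph{weights}. Thus $M$ is graded by the filtration degree $j$ and by the weight $\mu$, and we call $j-\mu$ the \emph{$y$-degree}. We write $Mx:=\sum_iMx_i$, and define $xM$ and $yM$ in the same way.

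\begin{lem}\label{sl2}
All weights are integers. There is a linear automorphism of $M$ which commutes with $W\times W$, changes the signs of the weights and maps $xM$ onto $yM$.
\end{lem}

\begin{proof}
By (i), $\ad\mathbf e$, $\ad\mathbf h$ and $\ad\mathbf f$ have filtration degrees $1$, $0$ and $-1$. They induce an action of $\mathfrak{sl}_2$ on $M$, compatible with the standard action on $\C[x,y]$ by derivations. This action preserves the total degree $2j-\mu$. The $x_i$ and $y_i$ have total degree $1$, so the components of $M$ for the total degree are finite-dimensional. Hence the action integrates to $SL_2(\C)$, and a representative of its nontrivial Weyl group element gives the automorphism.
\end{proof}

For an irreducible $W$-module $\chi$, consider the left $\C[x,y]\rtimes W$-module
$$
N^\chi:=(M/Mx)\otimes_{\C W}\chi .
$$
By (i) it is finitely generated over $\C[y]$, so its weights are bounded above. Let $\chi'$ be its highest weight space.

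\begin{lem}\label{weights}
Let $\chi$ be irreducible of level $r$.
\begin{enumerate}
\item[(i)] $N^\chi$ is nonzero with highest weight $mr$. The module $\chi'$ has level $r$, and $\dim\chi'\le\dim\chi$.
\item[(ii)] The left $\chi$-isotypic part of $M/xM$ is nonzero with highest weight $-mr$, and that of $M/yM$ is nonzero with lowest weight $mr$. These extreme weight spaces have level $r$ for the right action of $W$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition~\ref{bimodule}(ii), a finite free resolution of the right $\C[x,y]$-module $M$ stays exact modulo $x$. So $M/Mx$ has rank $|W|$ as a right $\C[y]$-module. By Galois descent, over the field $\C(y)^W$ it becomes $|W|$ copies of the regular representation. Therefore $N^\chi$ has rank $|W|\dim\chi$ over $\C[y]^W$, and rank $\dim\chi$ over $\C[y]$.

Proposition~\ref{bimodule}(ii) also gives $\gr(\cM/\cM x)=M/Mx$. Hence the $H_{c+m}$-module $\mathcal N:=(\cM/\cM x)\otimes_{\C W}\chi$ has the same weight spaces as $N^\chi$, as $W$-modules. Its highest weight space is killed by the $x_i$. If this space has a constituent of level $r'$, then the second formula in \eqref{euler}, used on both sides, shows that the highest weight is $(c+m)r'-cr$. This is an integer and $c$ is irrational, so $r'=r$ and the highest weight is $mr$.

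Now consider the map to $\mathcal N$ from the Verma module $\C[y]\otimes\chi'$. A nonzero kernel would contain a vector killed by the $x_i$, of some degree $j>0$ and some level $r''$. Then \eqref{euler} would give $(c+m)(r-r'')=j$, which is impossible. So the map is injective, and comparing the growth of the weight spaces gives $\dim\chi'\le\dim\chi$. This proves (i).

For $M/xM$ we exchange the two sides and use the first formula in \eqref{euler}. The highest weight is now $-(c+m)r+cr'$, where $r'$ is a level for the right action, so again $r'=r$. The assertion on $M/yM$ follows by Lemma~\ref{sl2}.
\end{proof}

\begin{lem}\label{bounds}
\begin{enumerate}
\item[(i)] The map $\chi\mapsto\chi'$ is a permutation of the irreducible $W$-modules.
\item[(ii)] The level $u$ part of $N^\chi/yN^\chi$ has weights $\geq mu$.
\item[(iii)] The level $u$ part of $\Ext^i_S(\C,N^\chi)$ has weights $\le mu$, for every $i$.
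\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi$ be irreducible of level $r$. The lowest weight space of the left $\psi$-isotypic part of $M/yM$ survives in $M/(yM+Mx)$, because $x$ raises weights. By Lemma~\ref{weights}(ii), $\psi$ therefore occurs in weight $mr$ in some $N^\chi$ with $\omega(\chi)=r$, that is, in $\chi'$. So $\bigoplus_\chi\chi'$ contains every irreducible module. Since $0<\dim\chi'\le\dim\chi$, each irreducible module occurs exactly once and each $\chi'$ is irreducible. This proves (i). Part (ii) is immediate from Lemma~\ref{weights}(ii).

By Proposition~\ref{bimodule}(ii), both $\Tor^S_i(\C,M/Mx)$ and $\Tor_i^S(M/xM,\C)$ are the $i$-th homology of the double Koszul complex $\Lambda\h^*\otimes M\otimes\Lambda\h^*$. The second description and Lemma~\ref{weights}(ii) show that the part of left level $u$ has weights $\le -mu+i$. Finally
$$
\Ext_S^i(\C,N^\chi)\cong\Tor^S_{n-i}(\C,N^\chi)\otimes\Lambda^n\h ,
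$$
and $\Lambda^n\h$ is the sign representation in weight $-n$. This gives (iii).
\end{proof}

\noindent{\bf Proof of Theorem \ref{vanishing}:}
Fix $m>0$. By Lemma~\ref{bounds}(i) we may write the given irreducible module as $\chi'$. Put $r:=\omega(\chi)=\omega(\chi')$, and decompose $N^\chi=\bigoplus_kN_k$ by $y$-degree. Each $N_k$ is a finite-dimensional $\A$-module, and $N_k=0$ for $k\ll0$. Choose $k$ minimal such that $N_k$ has a weight $>m(r-1)$. In weights $>m(r-1)$ we then have $yN_{k-1}=0$, so there $N_k$ embeds in $N^\chi/yN^\chi$.

Let $D$ be the dual of $N_k$, with the dual of weight $mr-j$ placed in degree $j\geq0$. It is a graded $\A$-module through the anti-involution which fixes $S$ and inverts $W$, and $\Tor_i^S(\C,D)$ is dual to $\Ext^i_S(\C,N_k)$. Parts (ii) and (iii) of Lemma~\ref{bounds} give:
\begin{enumerate}
\item[(a)] $D_j$ has level $<r$ for $0<j<m$;
\item[(b)] $\Tor_i^S(\C,D)_j$ has level $\geq r$ for $j<m$ and all $i$.
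\end{enumerate}
Hence $\Tor_0^S(\C,D)_j=0$ for $0<j<m$. By the choice of $k$, the module $D$ is nonzero in some degree $<m$. So $D_0\neq0$, and $D_0\cong\chi'$ since $\chi'$ is irreducible. Thus $S\otimes\chi'\to D$ is onto in degrees $<m$. In these degrees its kernel contains the defining relations of $D(\chi')$, by (a), and is generated by them, by (b) for $i=1$.

So $D$ and $D(\chi')$ agree in degrees $<m$, and the same is true of their Koszul complexes. Therefore (b) holds for $D(\chi')$. As $m$ is arbitrary, the theorem follows.\qed

\begin{cor}\label{torsionfree}
Let $\eps\in\C W$ be the central idempotent projecting onto level $\geq r$. Let $Y$ be a graded $\A[t]$-module of level $\le r$ which has a finite $\C[t]$-basis in degree $0$. Then $\A\eps\otimes_{\eps\A\eps}\eps Y$ has no $t$-torsion.
\end{cor}

\begin{proof}
The $\eps\A\eps$-module $\eps Y/t\eps Y$ lies in degree $0$, so it is a direct sum of modules $\chi=\eps D(\chi)$ with $\omega(\chi)=r$. The minimal graded projective resolution $P_\bullet$ of $D(\chi)$ has terms $S\otimes\Tor_i^S(\C,D(\chi))$. By Theorem~\ref{vanishing} these are summands of sums of shifts of $\A\eps$. Hence $\eps P_\bullet$ is a projective resolution of $\chi$ over $\eps\A\eps$, and $\A\eps\otimes_{\eps\A\eps}\eps P_\bullet=P_\bullet$. So $\Tor_1^{\eps\A\eps}(\A\eps,\chi)=0$. Now apply $\A\eps\otimes_{\eps\A\eps}-$ to the injection $t:\eps Y\to\eps Y$.
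\end{proof}

\section{The deformed cocenter and the proof of Theorem \ref{main}}

We begin with the facts on cells that we need. Let $C_w\in\C W$ be the Kazhdan--Lusztig basis at $v=1$, with $C_s=1+s$. The preorders $\le_L$ and $\le_{LR}$ are taken so that the identity is minimal. Each irreducible $\chi$ belongs to a two-sided cell $\mathbf c$, and we have $C_w\chi\neq0$ for some $w\in\mathbf c$, while $C_w\chi=0$ unless $w\le_{LR}\mathbf c$.

\begin{lem}\label{cells} {\rm(\cite[Chapter 5]{Lu1}, \cite[Chapters 14, 15]{Lu2})}
\begin{enumerate}
\item[(i)] We have $w\sim_{LR}w^{-1}$. If $z\le_Lw$ and $z\sim_{LR}w$, then $z\sim_Lw$.
\item[(ii)] If $\chi$ belongs to $\mathbf c$, then $\omega(\chi)=a(\mathbf c)-a(w_0\mathbf c)$, where $a$ is Lusztig's function. As $a$ is strictly increasing and $w_0$ reverses the order, the level is a strictly increasing function of the two-sided cell.
\end{enumerate}
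\end{lem}

Let $W^I$ be the set of shortest representatives for $W/W_I$, and $d$ its longest element. Every $z\in W^I$ satisfies $z\le_Ld$. Let $\cL\subseteq W^I$ be the left cell of $d$. Let $r$ be the level of the two-sided cell of $d$, and let $\eps$ be as in Corollary~\ref{torsionfree}.

\begin{lem}\label{full}
Let $Y\neq0$ be a finite-dimensional $\A$-module on which $S^W$ acts by evaluation at $\nu$. Then $\eps Y\neq0$.
\end{lem}

\begin{proof}
The generalized eigenspaces of $S$ in $Y$ are indexed by $W\nu$. So $Y\cong\C W\otimes_{\C W_I}\sigma$ as a $W$-module, for some $\sigma\neq0$. Now $C_d-d$ is a combination of elements shorter than $d$, and none of them lies in $dW_I$. Hence $C_d\otimes v\neq0$ for $0\ne v\in\sigma$. Finally $C_d=C_d\eps$ by Lemma~\ref{cells}(ii).
\end{proof}

Let $\cS$ be the category of Soergel bimodules over $S$, with morphisms of all degrees and with indecomposable objects $\sB_w$. Grading shifts of objects do not affect centers or cocenters, and we omit them. Let $\cS_\lam$ be the category of summands of their restrictions to $S^{W_\lam}$-$S$-bimodules. The functors $\Res:\cS\to\cS_\lam$ and $\Ind:=S\otimes_{S^{W_\lam}}-$ satisfy
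\begin{equation}\label{resind}
\Res\Ind\cong\Id^{\oplus|W_\lam|},\qquad \Ind\Res\cong\sB_{w_\lam}\otimes_S-,
\end{equation}
where $w_\lam$ is the longest element of $W_\lam$.

\begin{dfn}
Take the quotient of $\cS_\lam$ by the morphisms which factor through sums of the objects $\Res\sB_z$ with $z\notin W^I$. Let $\tP_\lam$ be its base change along $S\to\C[t]$, $f\mapsto f(t\nu)$, for the right action of $S$. Let $\tQ_\lam\subseteq\tP_\lam$ be the full subcategory of summands of sums of the $\Res\sB_z$ with $z\in\cL$. The specializations at $t=0$ are denoted by $\mathcal P_\lam$ and $\mathcal Q_\lam$.
\end{dfn}

The $\sB_z$ with $z\notin W^I$ span a left tensor ideal. So $\cS$ acts on $\tP_0$, and $\Ind$, $\Res$ and their adjunction descend to these categories. We shall use the following known results.

\begin{enumerate}
\item[(F1)] $\mathcal P_\lam$ is equivalent to the category of projective modules in $\O^\p_\lam$, compatibly with the gradings. The functors $\Res$ and $\Ind$ correspond to $T_0^\lam$ and $T_\lam^0$, and $\sB_z$ corresponds to the projective cover of $L(z^{-1}\cdot0)$ \cite{So1,So2,BGS,Ba}.
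\item[(F2)] $\mathcal Q_0$ corresponds to the projective-injective modules \cite{Ir}, \cite[Section 5]{MS}. The same then holds for $\mathcal Q_\lam$, by \eqref{resind}.
\item[(F3)] Let $B$ be the endomorphism algebra of an additive generator of $\mathcal Q_\lam$. Then $Z(\O_\lam^\p)\cong Z(B)$, by the double centralizer property \cite[Theorem 10.1]{St1}, \cite[Examples 2.7]{MS}. Moreover $B$ has a homogeneous symmetrizing form \cite[Theorem 1.2 and Section 4]{HL}.
\item[(F4)] Morphism spaces in $\cS/\langle\sB_z\mid z\notin W^I\rangle$ are free of finite rank over $S/(I)$ \cite{LW}. Hence morphism spaces in $\tP_0$ are free over $\C[t]$, and so are those in $\tP_\lam$, by adjunction.
\item[(F5)] There is an algebra isomorphism $\A\cong\Tr\cS$ which is the natural map on $S=\End(\sB_1)$ and sends $C_w$ to $[\id_{\sB_w}]$ \cite{EL}.
\end{enumerate}

Call $w\in W$ \emph{large} if its two-sided cell is not strictly below that of $d$. If $w$ is large and $z\in W^I$ satisfies $z\geq_{LR}w$, then $z\in\cL$ by Lemma~\ref{cells}(i). Therefore $\tQ_0$ is stable under $\cS$, and
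\begin{equation}\label{large}
\sB_w\otimes\tP_0\subseteq\tQ_0\qquad\text{for all large $w$.}
\end{equation}
By (F5), the inclusion of categories induces a map of graded $\A[t]$-modules
$$
\iota:\Tr\tQ_0\longrightarrow\Tr\tP_0 .
$$
Let $\tU:=(\C^X\otimes\sgn)[t]$, where $f\in S_j$ acts as multiplication by $t^jf|_X$.

\begin{lem}\label{trP}
We have $\Tr\tP_0\cong\tU$ as graded $\A[t]$-modules.
\end{lem}

\begin{proof}
By (F5), $\Tr\tP_0$ is generated over $\A[t]$ by $u:=[\id_{\sB_1}]$. We have $fu=f(t\nu)u$ for $f\in S$, and $(1+s_\alpha)u=0$ for $\alpha\in I$. These are defining relations for $\tU$, so there is a surjection $\tU\to\Tr\tP_0$. At $t=1$ the source is a simple $\A$-module. By (F4) the target at $t=1$ is the cocenter of a nonzero finite-dimensional algebra, hence is nonzero. So the kernel is $t$-torsion, and therefore zero.
\end{proof}

Let $E'\subseteq\Tr\tQ_0$ be the span of the classes $[\id_{\sB_z}]$ with $z\in\cL$. It is a quotient of the left cell module of $\cL$, so it has level $r$.

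\begin{lem}\label{iota}
The map $\iota$ restricts to an isomorphism $\eps\Tr\tQ_0\cong\eps\tU$. The module $\tU$ has level $\le r$, and $\iota(E')=E\otimes\sgn$.
\end{lem}

\begin{proof}
Let $w$ be large. By \eqref{large}, the action of $C_w$ on $\Tr\tQ_0$ factors through $\iota$, and $C_w\tU$ lies in the image of $\iota$. Likewise $C_w\tU_0\subseteq\iota(E')$, because $\tU_0$ is spanned by classes of identity maps. A $W$-module killed by $C_w$ for all large $w$ has level $<r$, by Lemma~\ref{cells}(ii). This applies to the kernel and the cokernel of $\iota$, which proves the first claim. It also applies to $\tU_0/\iota(E')$. So $\tU_0$ has level $\le r$, and $\iota(E')$ is its part of level $r$. This part is nonzero by Lemma~\ref{full}. Hence it is the eigenspace of $\Omega$ on $\C^X\otimes\sgn$ for the largest eigenvalue, which is $E\otimes\sgn$.
\end{proof}

\begin{lem}\label{generation}
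The $\A[t]$-module $\Tr\tQ_0$ is generated by $E'$.
\end{lem}

\begin{proof}
By the graded Nakayama lemma we may put $t=0$. The space $\Tr\mathcal Q_0$ is spanned by the classes $[\phi\otimes\id_{\sB_1}]$ with $w\in\cL$ and $\phi\in\End_\cS(\sB_w)$. Fix such a $\phi$. The category $\O_0^\p$ has finite global dimension, so by \eqref{large} there is a linear map
$$
\gamma:K_0(\O_0^\p)\otimes\C\longrightarrow\Tr\mathcal Q_0,\qquad \gamma([P])=[\phi\otimes\id_P]\quad\text{for $P\in\mathcal P_0$}.
$$
It suffices to show that the image of $\gamma$ lies in $\A E'$. For $P\in\mathcal Q_0$ we have $\gamma([P])=[\phi]\cdot[\id_P]\in\A E'$.

Let $L$ be a simple module whose projective cover is not in $\mathcal Q_0$, and let $P_\bullet$ be a finite projective resolution of $L$. For every $P\in\mathcal P_0$ the complex
$$
\Hom(P,\sB_w\otimes P_\bullet)\cong\Hom(\sB_{w^{-1}}\otimes P,P_\bullet)
$$
is acyclic, because $w^{-1}$ is large and hence $\Hom(\sB_{w^{-1}}\otimes P,L)=0$. So $\sB_w\otimes P_\bullet$ is a contractible complex in $\mathcal Q_0$, and its endomorphism $\phi\otimes\id$ is null-homotopic. The alternating sum of the classes of the components of a null-homotopic map vanishes in the cocenter. Thus $\gamma([L])=0$.

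By BGG reciprocity the Cartan matrix of $\O_0^\p$ is positive definite, so its principal submatrix indexed by $\cL$ is invertible. Therefore the classes $[P]$ with $P\in\mathcal Q_0$ and the classes $[L]$ just considered span $K_0(\O_0^\p)\otimes\C$.
\end{proof}

The next proposition supplies the freeness required in Proposition~\ref{lift}.

\begin{prop}\label{keyprop}
There is an isomorphism of graded $S^{W_\lam}[t]$-modules
$$
\Tr\tQ_\lam\cong\bigoplus_{j\geq0}G_j^\lam\,t^j\subseteq\C^X[t].
$$
In particular, $\Tr\tQ_\lam$ is free of rank $|X_\lam|$ over $\C[t]$.
\end{prop}

\begin{proof}
By Lemma~\ref{iota}, the multiplication map factors as
$$
\A\eps\otimes_{\eps\A\eps}\eps\tU\longrightarrow\Tr\tQ_0\stackrel{\iota}{\longrightarrow}\tU ,
$$
and the first arrow is onto by Lemma~\ref{generation}. Specialize the composite at $t=1$. Its source is then finite-dimensional, because $\A$ is finite over $S^W$ and $S^W$ acts by evaluation at $\nu$. Its kernel is killed by $\eps$, hence is zero by Lemma~\ref{full}. So the kernel of the unspecialized composite is $t$-torsion, and it vanishes by Corollary~\ref{torsionfree}. Therefore $\iota$ is injective. Its image is
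$$
\A[t](E\otimes\sgn)=\bigoplus_j(G_j\otimes\sgn)t^j .
$$

Now apply Lemma~\ref{transfer} to $\Res:\tQ_0\to\tQ_\lam$ and $\Ind:\tQ_\lam\to\tQ_0$. By \eqref{resind}, it identifies $\Tr\tQ_\lam$ with the image of $C_{w_\lam}=\sum_{w\in W_\lam}w$ on $\Tr\tQ_0$. This image is $\bigoplus_j(G_j^\lam\otimes\sgn)t^j$, and the identification is graded and $S^{W_\lam}[t]$-linear. For $j\gg0$ we have $G_j=\C^X$, and then $\dim G_j^\lam=|X_\lam|$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
Let $\tB$ be the endomorphism algebra of $\bigoplus_{z\in\cL}\Res\sB_z$ in $\tP_\lam$. By (F3), (F4) and Proposition~\ref{keyprop}, it satisfies the hypotheses of Proposition~\ref{lift}, with $Z(B)=Z(\O_\lam^\p)$ and $\Gamma_j=G_j^\lam$. It remains to identify $Z(B')$ and its action on $\Tr B'$.

The space $\Tr B'$ consists of the functions on $X$ which transform under $W_\lam$ by the sign character. Since $B'$ is symmetric, $Z(B')$ has dimension $|X_\lam|$ and acts faithfully on $\Tr B'$. The algebra $S^{W_\lam}$ maps to $Z(B')$ and acts on $\Tr B'$ by multiplication. It separates the $W_\lam$-orbits in $X$, so its image is $\C^{X_\lam}$. Comparing dimensions gives $Z(B')=\C^{X_\lam}$, and Proposition~\ref{lift} yields $Z(\O_\lam^\p)\cong\gr_F\C^{X_\lam}$.

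Finally, $X_\lam$ is in bijection with the double cosets $W_\lam wW_I$ such that $W_\lam\cap wW_Iw^{-1}=1$. These correspond to the free $W_I$-orbits in $W\cdot\lam$, which index the simple modules in $\O_\lam^\p$.\qed

\medskip
\noindent{\bf Proof of Corollary \ref{springer}:}
The top component of $Z(\O_0^\p)$ is dual to the lowest component $G_0=E$ of $\Tr\mathcal Q_0$. This gives the second assertion.

For the first, let $\nu$ come from a cocharacter. Its fixed points in $\mathcal B_e$ are indexed by $X$, and $\mathcal B_e$ has no odd cohomology \cite{DLP}. Equivariant localization identifies $H^*(\mathcal B_e)$, as an algebra and as an $\A$-module, with $\gr_{F'}\C^X$ for a $W$-stable algebra filtration $F'$ in which the linear functions lie in $F'_1$ (see \cite{GoM,Tr}). Put $\delta:=\dim\mathcal B_e$ and $G'_j:=(F'_{\delta-j-1})^\perp$, for the standard bilinear form on $\C^X$. Then $\gr_{G'}\C^X$ is $H_*(\mathcal B_e)$, and $G'_0$ is the top homology.

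If $H^{\mathrm{top}}(\mathcal B_e)\cong E$, then $G'_0=E$, since $E$ is a sum of isotypic components. The $\A$-module $H_*(\mathcal B_e)$ is generated by its top degree \cite[Section 3]{Ka}, so $G'_j=G_j$ for all $j$. Taking orthogonal complements, we find that $z\in F_k$ if and only if $zF'_i\subseteq F'_{i+k}$ for all $i$, that is, if and only if $z\in F'_k$.\qed

\begin{rem}\label{D4}
In type $A$, both $E$ and $H^{\mathrm{top}}(\mathcal B_e)$ are the least dominant Specht module in the permutation module $\C^X$. So we recover the isomorphism conjectured by Khovanov.

Let $\g$ be of type $D_4$. If $I$ is of type $A_2$, then $E$ and $H^{\mathrm{top}}(\mathcal B_e)$ are both the sum of the irreducible modules of dimensions $8$ and $6$, so $Z(\O_0^\p)\cong H^*(\mathcal B_e)$. Now let $I$ consist of the three end nodes, so that we may take for $X$ the $24$ coroots. The filtration of $\C^X$ by polynomial degree has quotients of dimensions $1,4,9,8,2$ and levels $12,6,4,0,0$. Thus $G_j$ is the orthogonal complement of the polynomials of degree $\le 2-j$, and $Z(\O_0^\p)$ has Poincar\'e polynomial $1+4q+9q^2+10q^3$. But $e$ has Jordan type $(3,2,2,1)$, and $\mathcal B_e$ has dimension $4$ and two irreducible components. So the two algebras are not isomorphic as graded algebras.
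\end{rem}

\begin{rem}
By \cite[Theorem 11]{So1}, a non-integral block of $\O$ is equivalent to an integral block for its integral Weyl group, compatibly with the labels of the simple modules. Such an equivalence matches the parabolic subcategories. Hence Theorem~\ref{main} also determines the centers of the non-integral blocks of $\O^\p$.
\end{rem}

\appendix
\section{}

Here we prove Proposition~\ref{bimodule}. We first build a trigonometric bimodule by vanishing conditions, in the manner of \cite{GKV}. Its basis comes from straight paths, a device used by Webster \cite{We} and Liu \cite{Li}.

Let $Q^\vee$ be the coroot lattice. The group $\tW:=Q^\vee\rtimes W$ acts on $\h$ by affine maps, and the affine roots $\widetilde\Phi:=\Phi+\Z$ lie in $S$. The nil-Hecke ring is the subring of $\C(\h)\rtimes\tW$ generated by $S$ and the elements $\partial_a:=a^{-1}(1-s_a)$, for the simple affine roots $a$. By \cite{KK} it has a left $S$-basis $\{\partial_w\}_{w\in\tW}$ with
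$$
\partial_w=\pm n_w^{-1}w+\text{shorter terms},
$$
where $n_w$ is the product of the positive affine roots made negative by $w^{-1}$.

For $\xi=(p,k)\in\h_{\mathbb R}\times\mathbb R$, put $w\xi:=(wp,k)$ and $\Psi_\xi:=\{a\in\widetilde\Phi\mid a(p)>k\}$. For two such points put
$$
\pi(\xi,\eta):=\prod_{a\in\Psi_\xi\setminus\Psi_\eta}(a-c)\in S .
$$
Since $c$ is irrational, the factors $a-c$ are pairwise coprime, and are coprime to all affine roots. Let $\cH(\xi,\eta)$ be the set of elements $\sum f_ww$ of the nil-Hecke ring such that $f_w\in\pi(\xi,w\eta)S[\widetilde\Phi^{-1}]$ for all $w$. We have $w(\pi(\xi,\eta))=\pi(w\xi,w\eta)$, and $\pi(\xi,\zeta)$ divides $\pi(\xi,\eta)\pi(\eta,\zeta)$. Hence
$$
\cH(\xi,\eta)\cH(\eta,\zeta)\subseteq\cH(\xi,\zeta).
$$
Also $\pi(\xi,\eta)\in\cH(\xi,\eta)$, and $\partial_a\in\cH(\xi,\xi)$ whenever $s_a\xi=\xi$.

For $k,l\in\Z$, put $\cH_{kl}:=\cH((p,k),(p',l))$. This does not depend on the points $p,p'$ chosen in the open fundamental alcove. We filter $\C(\h)\rtimes\tW$ and $\cH_{kl}$ by the maximal degree of the rational functions $f_w$. In the associated graded ring the translations commute with $S$, so $(S\otimes\C Q^\vee)^W$ is central there.

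\begin{lem}\label{basis}
The module $\gr\cH_{kl}$ is free over $S$ on either side. It is finitely generated of rank $|W|$ over $S\otimes\C Q^\vee$ on either side. The algebra $\cH_{kk}$ is generated by $S$ and the elements $\sigma_a:=s_a+(c-k)\partial_a$, and $\gr\cH_{kk}=(S\otimes\C Q^\vee)\rtimes W$.
\end{lem}

\begin{proof}
Let $w\in\tW$. For generic $p$ and $p'$, the segment from $p$ to $wp'$ crosses the root hyperplanes one at a time. It gives a reduced expression $w=s_{a_1}\cdots s_{a_\ell}$, and we put $w_i:=s_{a_1}\cdots s_{a_i}$. Let $\zeta_1,\dots,\zeta_\ell$ be the points above the crossings on the segment from $\zeta_0:=(p,k)$ to $\zeta_{\ell+1}:=(wp',l)$. Put $\eta_0:=\zeta_0$, $\eta_{\ell+1}:=(p',l)$ and $\eta_i:=w_i^{-1}\zeta_i$ for $1\le i\le\ell$. Then $s_{a_i}$ fixes $\eta_i$, so
$$
b_w:=\pi(\eta_0,\eta_1)\,\partial_{a_1}\,\pi(\eta_1,\eta_2)\cdots\partial_{a_\ell}\,\pi(\eta_\ell,\eta_{\ell+1})\in\cH_{kl}.
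$$
Along a segment, the condition $a\in\Psi_\zeta$ changes at most once. Therefore the coefficient of $w$ in $b_w$ is
$$
\pm n_w^{-1}\prod_{i=0}^{\ell}\pi(\zeta_i,\zeta_{i+1})=\pm n_w^{-1}\pi(\zeta_0,\zeta_{\ell+1}).
$$
All other terms of $b_w$ are shorter, and their coefficients have no larger degree.

If $w$ has maximal length in the support of an element of $\cH_{kl}$, then its coefficient lies in $n_w^{-1}S$, and hence in $n_w^{-1}\pi(\zeta_0,\zeta_{\ell+1})S$. By induction on the length, the $b_w$ form a left and a right $S$-basis of $\cH_{kl}$. Their symbols are again triangular, so they form a left and a right $S$-basis of $\gr\cH_{kl}$.

For $k=l$, the element $b_w$ is the product of the elements $(a_i+k-c)\partial_{a_i}=1-\sigma_{a_i}$, and $\sigma_a$ has symbol $s_a$. This proves the last sentence of the lemma. In general, right multiplication by $\pi((p',l),(p,k))$ embeds $\gr\cH_{kl}$ in $\gr\cH_{kk}$ as a left module. So $\gr\cH_{kl}$ is finitely generated over $(S\otimes\C Q^\vee)^W$. Its rank is $|W|$ by triangularity.
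\end{proof}

\noindent{\bf Proof of Proposition \ref{bimodule}:}
By Lemma~\ref{basis}, $\cH_{kk}$ is the degenerate double affine Hecke algebra with parameter $c-k$, in its polynomial representation. In particular the $\sigma_a$ generate a copy of $\C\tW$. We use the other standard faithful realization of this algebra \cite{Ch}, by differential-reflection operators in the variables $y$. There the translation by $\beta\in Q^\vee$ in this copy of $\tW$ acts as the function $e^{-\beta}$, and $x\in\h^*$ acts as
$$
-\partial_x-(c-k)\sum_{\alpha\in\Phi^+}\frac{\langle x,\alpha^\vee\rangle}{e^{\alpha^\vee}-1}\,s_\alpha .
$$
Replacing $e^{\alpha^\vee}-1$ by $\alpha^\vee$ gives the Dunkl realization of $H_{c-k}$.

Let $R:=(\C Q^\vee)^W$, embedded in each $\cH_{kk}$ through the $\sigma_a$, and let $\widehat R=\C[[y]]^W$ be its completion at the augmentation ideal. By Lemma~\ref{basis}, the filtration of $\cH_{kl}$ is bounded below and its pieces are finitely generated over $R$ on either side. Commutators with $R$ lower the filtration, so the left and right adic topologies on each piece agree. Let $\widehat\cH_{kl}$ be the union of the completed pieces. The products extend by continuity, and
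$$
\gr\widehat\cH_{kl}=\widehat R\otimes_R\gr\cH_{kl}.
$$
Since $(e^z-1)^{-1}-z^{-1}$ is a power series, we obtain a filtered embedding $H_{c-k}\subseteq\widehat\cH_{kk}$. On associated graded algebras it is the inclusion of $\C[x,y]\rtimes W$ in $\C[[y]][x]\rtimes W$.

Thus $\widehat\cH:=\widehat\cH_{-m,0}$ is a filtered $H_{c+m}$-$H_c$-bimodule, and $\C[x,y]^W$ acts on $\gr\widehat\cH$ in the same way from both sides. By Lemma~\ref{basis} and the flatness of $\widehat R$ over $R$, the module $\gr\widehat\cH$ is finitely generated of rank $|W|$ over $\C[[y]][x]$, and the Koszul complex of $x$ on it has no higher homology, on either side.

The operator $\ad\mathbf h$ preserves each piece of the filtration of $\widehat\cH$. Such a piece is a finitely generated $\C[[y]]$-module on which $[\ad\mathbf h,y_i]=-y_i$. Considering its finite-dimensional quotients by the powers of $(y)$, we see that it is the product of the generalized eigenspaces of $\ad\mathbf h$. Their direct sum is a finitely generated $\C[y]$-module whose completion is the given piece, and passing to this direct sum is exact.

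Let $\cM\subseteq\widehat\cH$ be the sub-bimodule on which $\ad\mathbf h$ is locally finite, and let $M:=\gr\cM$. Then (iii) holds, and $\gr\widehat\cH=\widehat R\otimes_{\C[y]^W}M$. The functor $\widehat R\otimes_{\C[y]^W}-$ is exact and kills no nonzero finitely generated graded module. Applying it in each filtration degree, we deduce (i) and (ii) from the corresponding properties of $\gr\widehat\cH$.\qed

\begin{thebibliography}{BLPPW}

\bibitem[Ba]{Ba} E.~Backelin, Koszul duality for parabolic and singular category $\O$, Represent. Theory 3 (1999).

\bibitem[BGS]{BGS} A.~Beilinson, V.~Ginzburg and W.~Soergel, Koszul duality patterns in representation theory, J. Amer. Math. Soc. 9 (1996).

\bibitem[BHLW]{BHLW} A.~Beliakova, K.~Habiro, A.~Lauda and B.~Webster, Current algebras and categorified quantum groups, J. Lond. Math. Soc. 95 (2017).

\bibitem[BEG]{BEG} Yu.~Berest, P.~Etingof and V.~Ginzburg, Cherednik algebras and differential operators on quasi-invariants, Duke Math. J. 118 (2003).

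\bibitem[BL]{BL} P.~Boixeda Alvarez and I.~Losev, Affine Springer fibers, Procesi bundles, and representations, Duke Math. J. 173 (2024).

\bibitem[BLPPW]{BLPPW} T.~Braden, A.~Licata, C.~Phan, N.~Proudfoot and B.~Webster, Localization algebras and deformations of Koszul algebras, Selecta Math. 17 (2011).

\bibitem[BLPW]{BLPW} T.~Braden, A.~Licata, N.~Proudfoot and B.~Webster, Quantizations of conical symplectic resolutions II, Ast\'erisque 384 (2016).

\bibitem[Br1]{Br1} J.~Brundan, Centers of degenerate cyclotomic Hecke algebras and parabolic category $\O$, Represent. Theory 12 (2008).

\bibitem[Br2]{Br2} J.~Brundan, Symmetric functions, parabolic category $\O$, and the Springer fiber, Duke Math. J. 143 (2008).

\bibitem[BO]{BO} J.~Brundan and V.~Ostrik, Cohomology of Spaltenstein varieties, Transform. Groups 16 (2011).

\bibitem[Ch]{Ch} I.~Cherednik, Double affine Hecke algebras, Cambridge Univ. Press, 2005.

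\bibitem[DLP]{DLP} C.~De Concini, G.~Lusztig and C.~Procesi, Homology of the zero-set of a nilpotent vector field on a flag manifold, J. Amer. Math. Soc. 1 (1988).

\bibitem[ES]{ES} M.~Ehrig and C.~Stroppel, 2-row Springer fibres and Khovanov diagram algebras for type D, Canad. J. Math. 68 (2016).

\bibitem[EL]{EL} B.~Elias and A.~Lauda, Trace decategorification of the Hecke category, J. Algebra 449 (2016).

\bibitem[GM]{GM} M.~Geck and G.~Malle, On special pieces in the unipotent variety, Experiment. Math. 8 (1999).

\bibitem[GR]{GR} M.~Geck and R.~Rouquier, Centers and simple modules for Iwahori--Hecke algebras, in: Finite reductive groups, Progr. Math. 141, Birkh\"auser, 1997.

\bibitem[GKV]{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot, Residue construction of Hecke algebras, Adv. Math. 128 (1997).

\bibitem[GKM]{GKM} M.~Goresky, R.~Kottwitz and R.~MacPherson, Homology of affine Springer fibers in the unramified case, Duke Math. J. 121 (2004).

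\bibitem[GoM]{GoM} M.~Goresky and R.~MacPherson, On the spectrum of the equivariant cohomology ring, Canad. J. Math. 62 (2010).

\bibitem[HL]{HL} J.~Hu and N.~Lam, Symmetric structure for the endomorphism algebra of projective-injective module in parabolic category, arXiv preprint, 2017.

\bibitem[HMSW]{HMSW} J.~Hu, A.~Mathas, L.~Shi and B.~Webster, The center conjecture for cyclotomic Hecke algebras and cohomology of quiver varieties, arXiv:2610.25101.

\bibitem[Ir]{Ir} R.~Irving, Projective modules in the category $\O_S$: self-duality, Trans. Amer. Math. Soc. 291 (1985).

\bibitem[Ka]{Ka} S.~Kato, A homological study of Green polynomials, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[Kh]{Kh} M.~Khovanov, Crossingless matchings and the cohomology of $(n,n)$ Springer varieties, Commun. Contemp. Math. 6 (2004).

\bibitem[KK]{KK} B.~Kostant and S.~Kumar, The nil Hecke ring and cohomology of $G/P$ for a Kac--Moody group $G$, Adv. Math. 62 (1986).

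\bibitem[LW]{LW} N.~Libedinsky and G.~Williamson, The anti-spherical category, Adv. Math. 405 (2022).

\bibitem[Li]{Li} W.~Liu, Derived equivalences for trigonometric double affine Hecke algebras, arXiv preprint.

\bibitem[Lu1]{Lu1} G.~Lusztig, Characters of reductive groups over a finite field, Princeton Univ. Press, 1984.

\bibitem[Lu2]{Lu2} G.~Lusztig, Hecke algebras with unequal parameters, Amer. Math. Soc., 2003.

\bibitem[MS]{MS} V.~Mazorchuk and C.~Stroppel, Projective-injective modules, Serre functors and symmetric algebras, J. Reine Angew. Math. 616 (2008).

\bibitem[SVV]{SVV} P.~Shan, M.~Varagnolo and E.~Vasserot, On the center of quiver Hecke algebras, Duke Math. J. 166 (2017).

\bibitem[So1]{So1} W.~Soergel, Kategorie $\O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe, J. Amer. Math. Soc. 3 (1990).

\bibitem[So2]{So2} W.~Soergel, The combinatorics of Harish-Chandra bimodules, J. Reine Angew. Math. 429 (1992).

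\bibitem[St1]{St1} C.~Stroppel, Category $\O$: quivers and endomorphism rings of projectives, Represent. Theory 7 (2003).

\bibitem[St2]{St2} C.~Stroppel, Parabolic category $\O$, perverse sheaves on Grassmannians, Springer fibres and Khovanov homology, Compos. Math. 145 (2009).

\bibitem[Tr]{Tr} D.~Treumann, A topological approach to induction theorems in Springer theory, Represent. Theory 13 (2009).

\bibitem[We]{We} B.~Webster, Koszul duality between Higgs and Coulomb categories $\O$, arXiv:1611.06541.

\end{thebibliography}

\end{document}
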